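\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Embedded Spheres that Fatten under Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 3$, we construct a smoothly embedded $n$-sphere in $\R^{n+1}$ whose level set flow fattens at its first singular time. Hence the mean curvature flow of embedded $n$-spheres is well posed exactly when $n\leq 2$. The examples are isotopic to the round sphere. For $n\geq4$ the singularities that cause the fattening are not isolated: they fill a round $(n-3)$-sphere.
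\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background and the main result}
Let $M^n\subset\R^{n+1}$ be a smooth closed embedded hypersurface. The \emph{level set flow} $t\mapsto F_t(M)$ of Evans--Spruck \cite{ES} and Chen--Giga--Goto \cite{CGG} continues the mean curvature flow (MCF) of $M$ through its singularities. The flow \emph{fattens} if $F_t(M)$ has nonempty interior for some $t$. In that case, arbitrarily small inward and outward perturbations of $M$ have evolutions that differ by a definite amount.

Evans and Spruck conjectured that a smooth closed hypersurface never fattens. Ilmanen and White \cite{White,IW} gave counterexamples of large genus in $\R^3$; see also Ketover \cite{Ket}. For $3\leq n\leq 6$, Angenent, Ilmanen and Vel\'azquez \cite{AIV} (see \cite{Ilm}) found self-shrinkers whose asymptotic cones fatten. Lee and Zhao \cite{LZ} turned these into closed examples, by doubling a compact piece of the shrinker and applying the fattening criterion of Chodosh, Daniels-Holgate and Schulze \cite{CDS}. The bound $n\leq6$ in \cite{AIV} is the range in which quadratic minimal cones are unstable.

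In $\R^3$, fattening requires topology. White \cite[Section 4]{White} conjectured that embedded spheres and tori have unique evolutions. For spheres this is now a theorem, by the work of Bamler--Kleiner \cite{BK} together with that of Brendle \cite{Br}, Choi--Haslhofer--Hershkovits \cite{CHH} and Hershkovits--White \cite{HW}. This raises the question of the dimensions in which embedded spheres have unique evolutions. We show that uniqueness fails for every $n\geq3$.

Write $\R^{n+1}=\R^3\times\R^{n-2}$, and let $G:=SO(n-2)$ act on the second factor. For $n=3$ this group is trivial.

\begin{theorem}\label{thm:main}
There are a constant $c>0$ and an asymptotically conical self-shrinker $\Sigma^3\subset\R^4$ with the following property. Let $n\geq3$, let $M\subset\R^{n+1}$ be a smooth closed connected embedded $G$-invariant hypersurface, and let $\Vcal$ be a $G$-invariant open set that meets $M$. Then an isotopy supported in $\Vcal$ takes $M$ to a smooth embedded $G$-invariant hypersurface $M'$ such that the following hold.
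\begin{enumerate}[(i)]
\item At its first singular time $T$, the singular set of the MCF of $M'$ is one $G$-orbit $\Ocal$. It is a round $(n-3)$-sphere, or a point if $n=3$.
\item The tangent flow at each point of $\Ocal$ is given by a rotation of $\Sigma\times\R^{n-3}$, with multiplicity one.
\item For all sufficiently small $t>0$,
\[
\{z:\dist(z,\Ocal)\leq c\sqrt t\,\}\subset F_{T+t}(M').
\]
\end{enumerate}
\end{theorem}

\subsection*{Well-posedness for spheres}
The round sphere is $G$-invariant. Combining Theorem \ref{thm:main} with Grayson's theorem \cite{Gr} for $n=1$ and the theorem quoted above for $n=2$, we obtain a complete answer.

\begin{corollary}
The level set flow of every smoothly embedded $n$-sphere in $\R^{n+1}$ is non-fattening if and only if $n\leq2$. For $n\geq3$, a fattening sphere can be chosen isotopic to the round sphere and arbitrarily close to it in Hausdorff distance.
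\end{corollary}

\begin{remark}[Comparison with earlier work]
For $3\leq n\leq6$ one could also look for fattening spheres by changing how the shrinker is closed up in \cite{LZ}. For $n\geq7$ the shrinkers of \cite{AIV} are not available. Our singularities are non-isolated once $n\geq4$, so the criterion of \cite{CDS} does not apply to them, and we prove fattening directly. We do not address White's conjecture for tori in $\R^3$.
\end{remark}

\subsection*{Idea of the proof of Theorem \ref{thm:main}}
Near a regular orbit, a $G$-invariant MCF is an MCF in $\R^4$ with a bounded forcing term. We use an $O(2)\times O(2)$-invariant shrinker $\Sigma\subset\R^4$ whose cone is close to the cone over the Clifford torus. Since $\Sigma$ is a solid torus, it can be inserted into a hypersurface of $\R^4$ without changing the isotopy class. This is the feature that the shrinkers of positive genus in $\R^3$ lack.

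In Section \ref{sec:ode} we construct $\Sigma$, together with a compact self-expanding barrier. The barrier satisfies a strict inequality, which absorbs the forcing term at small scales. Both come from the oscillation of minimal profile curves around the Clifford cone, described by Alencar \cite{Al}. This way of producing shrinkers and expanders is due to Angenent, Ilmanen and Vel\'azquez. We include proofs because \cite{AIV} is unpublished.

In Section \ref{sec:closed} we find a closed flow in the prescribed isotopy class that becomes singular like $\Sigma$ along a whole orbit. We use Wa\.zewski's principle, as Stolarski \cite{St} did for Ricci flow and Lee--Zhao \cite{LZ} did for MCF. Chen, Lee, Sun and Zhao \cite{CLSZ} have already realized products of asymptotically conical shrinkers with Euclidean factors as tangent flows of closed flows. We also need to control the isotopy class and the singular set, so Appendix \ref{app} proves the version that we use.

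In Section \ref{sec:fat} we place the barrier on one side of the flow and its mirror image on the other. Both contain the singular orbit in their interiors, and their intersection lies in the level set flow.

\section{Preliminaries and notation}

\subsection*{Preliminaries}
For a hypersurface with unit normal $\nu$ we put $H:=-\operatorname{div}\nu$, so that MCF has normal velocity $H$. Self-shrinkers satisfy $H=-\frac12X\cdot\nu$, and self-expanders satisfy $H=\frac12X\cdot\nu$.

Let a closed connected embedded hypersurface be given at time $t_0$. By \cite{ES,CGG}, there is a unique continuous viscosity solution of
\[
u_t=\Delta u-|\nabla u|^{-2}\,\nabla^2u(\nabla u,\nabla u)
\]
whose value at time $t_0$ is the truncated signed distance to the hypersurface. The level set flow is $\{u(\cdot,t)=0\}$. While the smooth flow $M_t$ exists, this set equals $M_t$, and $u(\cdot,t)$ has opposite signs on its two sides. If $\Psi:\R\to\R$ is continuous, then $\Psi\circ u$ is again a solution. In particular, so is $-u$. We use two standard forms of the avoidance principle.

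\begin{lemma}\label{lem:avoid}
Let $\eta\in\R$.
\begin{enumerate}[(i)]
\item If $u(\cdot,t)<\eta$ on $\bar B_\rho(z)$ and $0\leq 2ns<\rho^2$, then $u(z,t+s)<\eta$.
\item Suppose $t_1>t_0$ and $u(z_1,t_1)\geq\eta$. Let $\zeta$ be smooth near $(z_1,t_1)$, with $\zeta=0$ and $\nabla\zeta\neq0$ at that point. Suppose that $\zeta\geq0$ on $\{u\geq\eta,\ t\leq t_1\}$ near $(z_1,t_1)$. Then at $(z_1,t_1)$ the normal velocity $V$ of $\{\zeta=0\}$ satisfies $V\geq H$, where $\nu=\nabla\zeta/|\nabla\zeta|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is comparison with a shrinking sphere.

For (ii), the indicator function $I$ of $\{u\geq\eta\}$ is a decreasing limit of solutions $\Psi_k\circ u$, so it is a viscosity subsolution. The function $I-\zeta$ has a local maximum at $(z_1,t_1)$ relative to $\{t\leq t_1\}$, and such one-sided maxima suffice for the subsolution inequality. Thus $\zeta_t\leq|\nabla\zeta|\operatorname{div}\nu$. Since $V=-\zeta_t/|\nabla\zeta|$, this says $V\geq H$.
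\end{proof}

A properly embedded shrinker $\Sigma^3\subset\R^4$ is \emph{asymptotically conical} if, as $t\uparrow0$, the flow $\sqrt{-t}\,\Sigma$ converges in $C^\infty_{loc}(\R^4\setminus\{0\})$, with multiplicity one, to a cone with smooth embedded link. Then
\begin{equation}\label{eq:decay}
|\nabla^kA|\leq C_k\langle X\rangle^{-1-k},\qquad \langle X\rangle:=(1+|X|^2)^{1/2}.
\end{equation}
Let $\norm{\cdot}$ and $\norm{\cdot}_1$ be the $L^2$ and $H^1$ norms on $\Sigma$ with weight $e^{-|X|^2/4}$. On $\Sigma$ we have $(\Delta-\frac12X\cdot\nabla)|X|^2=6-|X|^2$. Integrating this against $g^2$ gives Ecker's inequality \cite{Ec}
\begin{equation}\label{eq:ecker}
\norm{\,|X|g\,}^2\leq16\norm{\nabla g}^2+12\norm g^2.
\end{equation}
Hence the weighted $H^1$ embeds compactly in the weighted $L^2$. The operator
\[
L:=\Delta-\tfrac12X\cdot\nabla+|A|^2+\tfrac12
\]
therefore has an orthonormal basis of smooth eigenfunctions, $L\phi_j=-\mu_j\phi_j$, with $\mu_j\to\infty$. Testing with the constant function shows that $\mu_1<0$.

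\subsection*{Notation}
Put $l:=n-3$, and write $z=(z',z'')\in\R^3\times\R^{l+1}$. Let $\Ocal$ be the $G$-orbit of the last standard basis vector. On $\Ucal:=\{\dist(\cdot,\Ocal)<1/2\}$ define
\[
\pi(z):=(z',|z''|-1)\in B_{1/2}\subset\R^4 .
\]
This map is $1$-Lipschitz, its fibers are the $G$-orbits, and $|\pi(z)|=\dist(z,\Ocal)$.

A $G$-invariant hypersurface in $\Ucal$ has the form $\pi^{-1}(N)$, and we call $N$ its \emph{profile}. At $X\in N$,
\begin{equation}\label{eq:drift}
H_{\pi^{-1}(N)}=H_N-\frac{l\,\nu_4}{1+X_4},\qquad\text{so}\qquad |H_{\pi^{-1}(N)}-H_N|\leq2l.
\end{equation}

For $X\in\R^4$ we put $x:=|(X_1,X_2)|$ and $y:=|(X_3,X_4)|$. We write
\[
(x,y)=r(\cos\varphi,\sin\varphi),\qquad \psi:=2\varphi-\tfrac\pi2\in[-\tfrac\pi2,\tfrac\pi2].
\]
The Clifford cone is $\{\psi=0\}$. The isometry $\sigma(X):=(X_3,X_4,X_1,X_2)$ takes $\psi$ to $-\psi$.

\section{Construction of the barrier and the shrinker}\label{sec:ode}

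A curve in the $(x,y)$-quadrant generates an $O(2)\times O(2)$-invariant hypersurface of $\R^4$. Parametrize the curve by arclength, with tangent $(\cos\theta,\sin\theta)$ and normal $\nu=(-\sin\theta,\cos\theta)$. Then
\[
H=\theta'+\frac{\sin\theta}x-\frac{\cos\theta}y.
\]
For $a>0$ and $\kappa,h\in\R$, let $\gamma[a,\kappa,h]$ be the solution of
\begin{equation}\label{eq:soliton}
H+\tfrac\kappa2X\cdot\nu=-h
\end{equation}
that leaves the $x$-axis perpendicularly at $(a,0)$. Near that point it is a graph $x=\xi(y)$, and \eqref{eq:soliton} reads
\[
\Big(\frac{y\xi_y}{W}\Big)_y=y\Big(\frac1{\xi W}+\frac{\kappa(y\xi_y-\xi)}{2W}+h\Big),\qquad W:=\sqrt{1+\xi_y^2}.
\]
Integrating from $y=0$ and applying the contraction principle gives a unique solution. It generates a smooth hypersurface and depends continuously on $(a,\kappa,h)$.

Now let $h=0$, and put $\alpha:=\theta-\varphi$. Then $X\cdot\nu=-r\sin\alpha$, and \eqref{eq:soliton} becomes
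\[
r'=\cos\alpha,\qquad r\psi'=2\sin\alpha,\qquad r\alpha'=-2\cos\alpha\tan\psi-\big(3-\tfrac\kappa2r^2\big)\sin\alpha .
\]
The function $J:=\cos\psi\cos\alpha$ vanishes at the initial point and satisfies
\begin{equation}\label{eq:J}
rJ'=\big(3-\tfrac\kappa2r^2\big)\cos\psi\sin^2\alpha .
\end{equation}
As long as $\kappa r^2<6$, the function $J$ is therefore positive and nondecreasing. In that range the curve stays away from the axes and is a graph $\psi=\psi(r)$. Put $p:=\tan\alpha$, and let a dot denote $r\frac{d}{dr}$. Then
\begin{equation}\label{eq:system}
\dot\psi=2p,\qquad \dot p=-(1+p^2)\Big(2\tan\psi+\big(3-\tfrac\kappa2r^2\big)p\Big).
\end{equation}

\begin{lemma}\label{lem:wind}
Let $\kappa=\pm1$ and $\epsilon>0$. There is $a_0\in(0,2)$ such that the following hold.
\begin{enumerate}[(i)]
\item For $a\in(0,a_0)$, the curve $\gamma[a,\kappa,0]$ is a graph over $r\in(a,8]$, and $|\psi(8)|+|p(8)|<\epsilon$.
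\item There are $a_\pm\in(0,a_0)$ for which $\psi(8)=0$ and $\pm p(8)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By uniqueness for \eqref{eq:system}, the vector $(\psi,p)$ never vanishes on these curves. Let $\omega(r)$ be its continuous argument, normalized by $\omega\to\pi/2$ as $r\downarrow a$. Where $\psi=0$ we have $\dot\omega=-2$, so $\omega$ crosses the values in $\frac\pi2+\pi\mathbb Z$ only downward.

First consider $\gamma[1,0,0]$, for which \eqref{eq:system} is autonomous. By \eqref{eq:J} and LaSalle's invariance principle, $(\psi,p)\to(0,0)$ as $r\to\infty$. Hence $J\to1$. Moreover,
\[
\dot\omega=-\frac{2\psi^2+3\psi p+2p^2}{\psi^2+p^2}+o(1)\leq-\frac12+o(1),
\]
so $\omega\to-\infty$.

As $a\to0$, the curve $a^{-1}\gamma[a,\kappa,0]=\gamma[1,\kappa a^2,0]$ converges to $\gamma[1,0,0]$ on compact sets. Since $J$ is nondecreasing for $r\leq2$, we get $J(2)\to1$, that is, $(\psi,p)(2)\to(0,0)$. Continuous dependence on $[2,8]$ near the zero solution of \eqref{eq:system} proves (i).

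For each fixed $\Lambda>1$ and small $a$, we have $\omega(8)\leq\omega(\Lambda a)+\pi$. Therefore $\omega(8)\to-\infty$ as $a\to0$. Since $\omega(8)$ is continuous in $a$, it takes values in both $\frac\pi2+2\pi\mathbb Z$ and $-\frac\pi2+2\pi\mathbb Z$. This proves (ii).
\end{proof}

For $r\geq8$ we use the variable $q:=r^2p$, for which
\begin{equation}\label{eq:q}
\dot\psi=\frac{2q}{r^2},\qquad \dot q=2q+(1+p^2)\,r^2\Big(\Big(\frac\kappa2-\frac3{r^2}\Big)q-2\tan\psi\Big).
\end{equation}
We also use that $|\tan\psi|\leq2|\psi|$ when $|\psi|\leq1$.

\begin{proposition}[The barrier]\label{prop:barrier}
There are $c>0$ and $\beta\in(0,\frac14]$ with the following property. For every $R\geq16$ there are $h>0$ and a compact region $K\subset\bar B_R\subset\R^4$ such that:
\begin{enumerate}[(i)]
\item $\bar B_c\subset K$;
\item $\partial K\cap B_R$ is smooth and satisfies $H=\frac12X\cdot\nu+h$, where $\nu$ is the outer normal of $K$;
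\item $\psi\geq3\beta$ on $K\cap\partial B_R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:wind} with $\kappa=-1$ and $\epsilon=1$, and put $c:=a_+$. By \eqref{eq:J}, the curve $\gamma[c,-1,0]$ is a graph over $(c,\infty)$. For $r\geq8$ we have $\cos\psi\geq J(8)>2^{-1/2}$, and so $|\psi|<1$. Choose $r_1\in(8,9)$ with $\psi(r_1)>0$ and $q(r_1)>0$.

At a point with $r\geq r_1$, $\psi>0$ and $q=-16\psi$, we have $2\tan\psi\leq|q|/4$. There \eqref{eq:q} gives
\[
\dot q+16\dot\psi\geq\Big(\frac{r^2}4-2-\frac{32}{r^2}\Big)|q|>0 .
\]
Thus $q>-16\psi$ for as long as $\psi>0$. This gives $\dot\psi\geq-32\psi/r^2$. Since $\int_8^\infty32r^{-3}dr=\frac14$, it follows that $\psi$ stays positive and that
\[
\psi(r)\geq4\beta:=e^{-1/4}\psi(r_1)\qquad\text{for all }r\geq r_1 .
\]

Fix $R\geq16$. For small $h>0$, continuous dependence shows that $\gamma[c,-1,h]$ is a graph $\psi=\psi_h(r)$ over $(c,R]$, with $\psi_h(R)\geq3\beta$. Put
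\[
K:=\bar B_c\cup\{c<r\leq R,\ \psi\geq\psi_h(r)\}.
\]
Its boundary in $B_R$ is generated by this curve. The outer normal of $K$ is the negative of the normal used in \eqref{eq:soliton}, which gives (ii).
\end{proof}

We fix these constants $c$ and $\beta$ from now on.

\begin{proposition}[The shrinker, cf.\ \cite{AIV}]\label{prop:shrinker}
For some $a\in(0,2)$, the curve $\gamma[a,1,0]$ is a graph $\psi=\psi_\Sigma(r)$ over $(a,\infty)$, with $|\psi_\Sigma|\leq\beta$ for $r\geq8$. It generates an asymptotically conical shrinker $\Sigma$ diffeomorphic to $S^1\times\R^2$.
\end{proposition}

\begin{proof}
Let $\kappa=1$ and $r\geq8$. Since $\frac12-\frac3{64}-\frac14>\frac15$, equation \eqref{eq:q} gives
\begin{equation}\label{eq:expel}
q\dot q\geq\tfrac15r^2q^2\qquad\text{whenever }|\psi|\leq1\text{ and }|q|\geq16|\psi| .
\end{equation}
By Lemma \ref{lem:wind}, choose $a_0$ so that $|\psi(8)|<\beta/2$ and $|q(8)|<16\beta$ for all $a\in(0,a_0)$. As long as $|q|\leq16\beta$, we have
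\[
|\psi|\leq\frac\beta2+\int_8^\infty32\beta r^{-3}dr<\beta,
\]
and the solution can be continued.

Let $I_\pm$ be the set of $a\in(0,a_0)$ for which $q$ first leaves $(-16\beta,16\beta)$ through $\pm16\beta$. By \eqref{eq:expel} the exit is transverse, so $I_+$ and $I_-$ are disjoint open sets.

For $a=a_+$ we have $q>16|\psi|$ at $r=8$. While this inequality holds, $\dot q\geq r^2q/5>16|\dot\psi|$. So it persists, and $q$ grows until it reaches $16\beta$. Hence $a_+\in I_+$, and likewise $a_-\in I_-$. Since $(0,a_0)$ is connected, some $a$ lies in neither set.

For this $a$ the graph is defined for all $r>a$, and $|p|\leq16\beta r^{-2}$ for $r\geq8$. So $\psi_\Sigma$ has a limit $\psi_\infty$. Away from the origin, $\sqrt{-t}\,\Sigma$ converges in $C^1_{loc}$ to the cone $\{\psi=\psi_\infty\}$. The interior estimates for graphical MCF \cite{EH} show that the convergence is smooth.
\end{proof}

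\section{Closed flows with a singular orbit}\label{sec:closed}

From now on we shift time so that the singularity occurs at $t=0$.

\begin{definition}\label{def:model}
A \emph{model family} is a smooth family $\bar M_t$, $t\in[t_*,0)$, of closed connected embedded $G$-invariant hypersurfaces such that:
\begin{enumerate}[(i)]
\item for some $r_0\in(0,\frac14)$, the profile of $\bar M_t$ equals $\sqrt{-t}\,\Sigma$ in $B_{r_0}$;
\item it extends smoothly to $t=0$ as a family of properly embedded hypersurfaces of $\R^{n+1}\setminus\Ocal$.
\end{enumerate}
\end{definition}

A model family need not move by mean curvature. The next proposition, proved in Appendix \ref{app}, corrects it to a flow.

\begin{proposition}\label{prop:flow}
Let $\bar M_t$ be a model family. For every $t_0<0$ sufficiently close to $0$, there is a smooth embedded $G$-invariant MCF $M_t$, $t\in[t_0,0)$, with the following properties.
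\begin{enumerate}[(i)]
\item $M_{t_0}$ is obtained from $\bar M_{t_0}$ by an isotopy supported in $\pi^{-1}(B_{r_0})$.
\item $|A_{M_t}|(z)\leq C\,(\dist(z,\Ocal)^2-t)^{-1/2}$.
\item The profiles $N_t$ of $M_t$ satisfy $N_t/\sqrt{-t}\to\Sigma$ as $t\uparrow0$, locally smoothly and with multiplicity one.
\end{enumerate}
\end{proposition}

We now show that model families exist in the required isotopy class.

\begin{lemma}\label{lem:model}
Let $M$ and $\Vcal$ be as in Theorem \ref{thm:main}. After a similarity of $\R^{n+1}$ that commutes with $G$, there is a model family with $\pi^{-1}(B_{r_0})\subset\Vcal$ whose members are obtained from $M$ by isotopies supported in $\Vcal$.
\end{lemma}

\begin{proof}
Choose a point of $M\cap\Vcal$ with $z''\neq0$, after a translation if $n=3$. Choose a very close point that is not on $M$. By a dilation and a translation, we may take the orbit of the second point to be $\Ocal$. Then there is a ball $B'\subset B_{1/2}$ containing $0$ such that $\pi^{-1}(B')\subset\Vcal$, and such that the profile $N$ of $M$ meets $B'$ in a disk that misses $0$. Choose $\rho>0$ with $\bar B_\rho\subset B'\setminus N$.

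Join $N$ to $\partial B_\rho$ by a thin tube in $B'\setminus B_\rho$, attached near a point of the circle $\{x=0,\ y=\rho\}$. The ball $B_\rho$ and the solid tube together form a ball attached to $N$ along a disk. So the connected sum $N\#\partial B_\rho$ is isotopic to $N$ within $B'$.

We replace the quarter circle that generates $\partial B_\rho$ by an arc $\gamma_t$. Let $\chi_1$ be a cutoff function equal to $1$ for $r\leq\rho/4$ and to $0$ for $r\geq\rho/2$. For small $|t|$, the arc $\gamma_t$ begins as the graph
\[
\psi=\psi_\infty+\chi_1(r)\big(\psi_\Sigma(r/\sqrt{-t})-\psi_\infty\big),\qquad a\sqrt{-t}\leq r\leq\rho/2 .
\]
It continues, independently of $t$, as a graph over $[\rho/2,\rho)$ that turns toward the $y$-axis and merges smoothly into the circle $\{r=\rho\}$. It then follows that circle to the $y$-axis. We take the tube so thin that it is attached within this last part.

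The arc $\gamma_t$ is isotopic to the quarter circle within $\{r\leq\rho\}$, keeping the last part fixed. To see this, note that $\psi$ is an increasing function of $r$ near both ends of the graphical part. Deform it linearly to an increasing function with the same germs at the ends. The arc is then a graph $r=r(\psi)$, which we deform linearly to $r=\rho$.

Let $Z_t$ be the $3$-sphere generated by $\gamma_t$. Then $N\#Z_t$ is isotopic to $N$ within $B'$. Let $\bar M_t$ equal $\pi^{-1}(N\#Z_t)$ in $\Ucal$, and $M$ elsewhere. Condition (i) of Definition \ref{def:model} holds with $r_0=\rho/4$. Condition (ii) holds because $\Sigma$ is asymptotically conical.
\end{proof}

\section{Fattening along the singular orbit}\label{sec:fat}

\begin{proposition}\label{prop:fat}
Let $M_t$ be a flow as in Proposition \ref{prop:flow}, and let $u$ be the level set function starting from $M_{t_0}$. Then for all sufficiently small $t>0$, we have $u(\cdot,t)=0$ on $\{\dist(\cdot,\Ocal)\leq c\sqrt t\,\}$.
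\end{proposition}

\begin{proof}
Choose $R\geq16$ so large that $\rho:=R\sin(\beta/2)$ satisfies $\rho^2>4n$. Let $K$ and $h$ be given by Proposition \ref{prop:barrier}. Put
\[
D_t:=\pi^{-1}(\sqrt t\,K),\qquad Y:=\{R/2\leq r\leq2R,\ \psi\geq2\beta\}\subset\R^4 .
\]
By Proposition \ref{prop:barrier}(iii),
\begin{equation}\label{eq:balls}
\bar B_\rho(X)\subset Y\qquad\text{for every }X\in K\cap\partial B_R .
\end{equation}

The compact connected sets $Y$ and $\sigma(Y)$ are disjoint from $\Sigma$, by Proposition \ref{prop:shrinker}. They are joined by an arc in $\{r=R\}$ that crosses $\Sigma$ exactly once, transversally. By Proposition \ref{prop:flow}(iii), there is $t_1>0$ such that both statements remain true for $N_{-t}/\sqrt t$ in place of $\Sigma$, whenever $0<t\leq t_1$. We also take $2R\sqrt{t_1}<r_0$ and $2l\sqrt{t_1}<h$. After replacing $u$ by $-u$ if necessary, we have for $0<t\leq t_1$
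\begin{equation}\label{eq:signs}
u(\cdot,-t)<0\ \text{ on }\pi^{-1}(\sqrt t\,Y),\qquad u(\cdot,-t)>0\ \text{ on }\pi^{-1}(\sqrt t\,\sigma(Y)).
\end{equation}

Let $z\in\pi^{-1}(\sqrt t\,(K\cap\partial B_R))$. Since $\pi$ is $1$-Lipschitz, \eqref{eq:balls} and \eqref{eq:signs} give $u(\cdot,-t)<0$ on $\bar B_{\rho\sqrt t}(z)$. Lemma \ref{lem:avoid}(i), with $s=2t$, then shows that
\begin{equation}\label{eq:lateral}
u(\cdot,t)<0\quad\text{on }\pi^{-1}(\sqrt t\,(K\cap\partial B_R)),\qquad0<t\leq t_1 .
\end{equation}

Fix $\eta>0$. We claim that $u(\cdot,t)<\eta$ on $D_t$ for all $t\in(0,t_1]$. The hypersurfaces $M_t$ approach every point of $\Ocal$ as $t\uparrow0$, so $u=0$ on $\Ocal\times\{0\}$. By continuity, the claim holds for very small $t$. Suppose that it first fails at time $t_2$, at a point $z_2\in D_{t_2}$.

Lemma \ref{lem:avoid}(i), applied to small balls shortly before time $t_2$, gives $u(\cdot,t_2)<\eta$ in the interior of $D_{t_2}$. Together with \eqref{eq:lateral}, this shows that $\pi(z_2)=\sqrt{t_2}\,X$ for some $X\in\partial K\cap B_R$. Near $(z_2,t_2)$, write $D_t=\{\zeta(\cdot,t)\leq0\}$ with $\zeta$ smooth and $\nabla\zeta\neq0$. By Lemma \ref{lem:avoid}(ii), the outward velocity of $\partial D_t$ satisfies $V\geq H$ at $(z_2,t_2)$. However, \eqref{eq:drift} and Proposition \ref{prop:barrier}(ii) give
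\[
H\geq\frac1{\sqrt{t_2}}\Big(\frac12X\cdot\nu+h\Big)-2l=V+\frac h{\sqrt{t_2}}-2l>V .
\]
This contradiction proves the claim.

Letting $\eta\downarrow0$, we obtain $u(\cdot,t)\leq0$ on $\pi^{-1}(\sqrt t\,K)$. The same argument applied to $-u$ and $\sigma(K)$ gives $u(\cdot,t)\geq0$ on $\pi^{-1}(\sqrt t\,\sigma(K))$. Both $K$ and $\sigma(K)$ contain $\bar B_c$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The conclusions are invariant under parabolic scaling and translation, so we may use the model family of Lemma \ref{lem:model}. Apply Proposition \ref{prop:flow} to it, and put $M':=M_{t_0}$ and $T:=-t_0$. Then $M'$ is obtained from $M$ by an isotopy supported in $\Vcal$.

Proposition \ref{prop:flow}(iii) gives (ii). Since $\Sigma$ is not flat, every point of $\Ocal$ is singular. By Proposition \ref{prop:flow}(ii), no other point is singular at that time. This gives (i). Proposition \ref{prop:fat} gives (iii).
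\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:flow}}\label{app}

Put $\tau:=-\log(-t)$, $\tau_0:=-\log(-t_0)$ and
\[
d(z,t):=(\dist(z,\Ocal)^2-t)^{1/2}.
\]
Constants in this appendix may depend on $n$ and on the model family, but not on $\tau_0$.

By Definition \ref{def:model}, and because $\Sigma$ is asymptotically conical, the model family has bounded geometry at scale $d$. That is, $|\nabla^kA|\leq C_kd^{-1-k}$, its normal speed is at most $C/d$, and it has an embedded tubular neighborhood of width $d/C$.

For small $\delta>0$, we call a $G$-invariant hypersurface $M_t$ \emph{$\delta$-close} if it is the normal graph over $\bar M_t$ of a function $w$ with
\[
d^{-1}|w|+|\nabla w|+d\,|\nabla^2w|\leq\delta .
\]
Such a hypersurface is embedded and satisfies $|A|\leq C/d$. Near $\Ocal$, its rescaled profile $e^{\tau/2}N_t$ is the normal graph of a function $v(\cdot,\tau)$ on $\Sigma\cap B_{r_0e^{\tau/2}}$, and
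\begin{equation}\label{eq:vsmall}
\langle X\rangle^{-1}|v|+|\nabla v|+\langle X\rangle|\nabla^2v|\leq\delta .
\end{equation}
Fix a cutoff function $\chi_0$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. On $\Sigma$ define
\[
f(X,\tau):=\chi_0\big(r_0^{-1}e^{-\tau/2}|X|\big)\,v(X,\tau).
\]

\begin{lemma}\label{lem:error}
Along a $\delta$-close MCF we have $f_\tau=Lf+\mathcal E$, where
\[
\Big|\int_\Sigma\mathcal E\,g\,e^{-|X|^2/4}\Big|\leq C\big(\delta\norm f_1+e^{-\tau/2}\big)\norm g_1
\]
for every $g$ in the weighted $H^1$. The constant $C$ is independent of small $\delta$.
\end{lemma}

\begin{proof}
Let $\nu_v$ and $H_v$ be the normal and the mean curvature of the graph of $v$. By \eqref{eq:drift},
\[
v_\tau=\frac{H_v+\frac12(X+v\nu)\cdot\nu_v}{\nu\cdot\nu_v}+O(e^{-\tau/2}),\qquad \frac{\nu_v}{\nu\cdot\nu_v}=\nu-(I-vA)^{-1}\nabla v,
\]
where $A=-d\nu$. By \eqref{eq:decay} and \eqref{eq:vsmall}, the tensors $vA$ and $\nabla v$ and their first derivatives are $O(\delta)$.

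The usual expansion of the mean curvature of a normal graph is
\[
\frac{H_v}{\nu\cdot\nu_v}=H+\Delta v+|A|^2v+a^{ij}\nabla_{ij}v+O\big(|A|(|vA|+|\nabla v|)^2+|v||\nabla A||\nabla v|\big).
\]
Here $a^{ij}$ is the difference between the inverse metrics of the graph and of $\Sigma$. It is a smooth function of $(vA,\nabla v)$ that vanishes at $0$, so $|a^{ij}|+|\nabla a^{ij}|\leq C\delta$. Since $|X||A|\leq C$, we also have
\[
\frac{(X+v\nu)\cdot\nu_v}{\nu\cdot\nu_v}=X\cdot\nu+v-X\cdot\nabla v+O(|v||\nabla v|).
\]
Using the shrinker equation, we obtain
\begin{equation}\label{eq:v}
v_\tau=Lv+a^{ij}\nabla_{ij}v+O\big(\delta|v|+\delta|\nabla v|+e^{-\tau/2}\big).
\end{equation}

The cutoff produces further terms of size $O(\langle X\rangle)$, supported in $\{|X|\geq\frac12r_0e^{\tau/2}\}$. Their weighted $L^2$ norm is $O(e^{-\tau/2})$. Thus
\[
\mathcal E=a^{ij}\nabla_{ij}f+\mathcal E',\qquad \norm{\mathcal E'}\leq C\big(\delta\norm f_1+e^{-\tau/2}\big).
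\]
After one integration by parts, the pairing of $a^{ij}\nabla_{ij}f$ with $g$ is at most $C\delta\norm{\nabla f}\,(\norm g_1+\norm{\,|X|g\,})$ in absolute value. Now apply \eqref{eq:ecker}.
\end{proof}

Let $E\neq\{0\}$ be the span of the $\phi_j$ with $\mu_j\leq0$. Write $g=g_++g_-$, with $g_+\in E$ and $g_-\perp E$. Fix $\lambda\in(0,\frac12)$ smaller than the least positive $\mu_j$, and define
\[
Q(\tau):=e^{2\lambda(\tau-\tau_0)}\big(\norm{f_+}^2-\norm{f_-}^2\big).
\]

\begin{lemma}\label{lem:Q}
There are $\delta,c_1,C_1>0$ such that along every $\delta$-close MCF,
\begin{equation}\label{eq:Q}
Q'(\tau)\geq e^{2\lambda(\tau-\tau_0)}\big(c_1\norm f^2-C_1e^{-\tau}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathfrak b$ be the quadratic form of $L+\lambda$. On the finite-dimensional space $E$ we have $\mathfrak b(g)\geq\lambda\norm g^2\geq C^{-1}\norm g_1^2$. On $E^\perp$ we have both $\mathfrak b(g)\leq-C^{-1}\norm g^2$ and $\mathfrak b(g)\leq-\norm{\nabla g}^2+C\norm g^2$. Hence $\mathfrak b(g)\leq-C^{-1}\norm g_1^2$ there, for a larger $C$.

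Pair the equation for $f$ with $f_+-f_-$, and note that $\norm{f_+-f_-}_1\leq C\norm f_1$. By Lemma \ref{lem:error},
\begin{align*}
\tfrac12e^{-2\lambda(\tau-\tau_0)}Q'&\geq\mathfrak b(f_+)-\mathfrak b(f_-)-C\big(\delta\norm f_1+e^{-\tau/2}\big)\norm f_1\\
&\geq(C^{-1}-C\delta)\norm f_1^2-Ce^{-\tau/2}\norm f_1 .
\end{align*}
Choose $\delta$ small and use Young's inequality.
\end{proof}

We fix this $\delta$ and choose the initial data. Multiply $E$ by a fixed compactly supported cutoff function that equals $1$ on a sufficiently large ball. This gives a space $E'\subset C^\infty_c(\Sigma)$ on which $g\mapsto g_+$ is an isomorphism onto $E$, and on which $\norm{g_+}^2-\norm{g_-}^2$ is positive definite. Put $\epsilon:=e^{-\tau_0/4}$, and consider the solid ellipsoid
\[
\Bcal:=\{g\in E':\norm{g_+}^2-\norm{g_-}^2\leq\epsilon^2\}.
\]
For $g\in\Bcal$ and $\tau_0$ large, let $M^g_{t_0}$ be the graph over $\bar M_{t_0}$ with $v(\cdot,\tau_0)=g$ near $\Ocal$ and $w=0$ elsewhere. Let $M^g_t$ be its MCF. Then
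\begin{equation}\label{eq:initial}
f(\cdot,\tau_0)=g,\qquad0\leq Q(\tau_0)\leq\epsilon^2,\qquad d^{k-1}|\nabla^kw|\leq C_k\epsilon\ \text{ at }t=t_0 .
\end{equation}

\begin{lemma}\label{lem:improve}
The following holds for all sufficiently large $\tau_0$. Suppose that on $[\tau_0,\tau_1]$ the flow $M^g_t$ is smooth and $\delta$-close, and that $Q\leq\epsilon^2$ there. Then
\begin{equation}\label{eq:L2}
\int_{\tau_0}^{\tau_1}\norm f^2\,d\tau\leq C\epsilon^2,
\end{equation}
and the flow is $\frac\delta2$-close on $[\tau_0,\tau_1]$.
\end{lemma}

\begin{proof}
Integrating \eqref{eq:Q}, and using $2\lambda<1$ and $Q(\tau_0)\geq0$, gives \eqref{eq:L2}.

At scale $d$, the flow is locally a graph with bounded $C^2$ norm. By \eqref{eq:initial}, its initial data have bounded derivatives of every order at that scale. Parabolic estimates up to the initial time therefore give
\begin{equation}\label{eq:higher}
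d^{k-1}|\nabla^kw|\leq C_k\qquad\text{for all }k .
\end{equation}
By interpolation, it suffices to show that $\sup|w|/d\to0$ as $\tau_0\to\infty$. Fix a large number $\Lambda$. Below, $o(1)$ denotes a quantity that tends to $0$ as $\tau_0\to\infty$ with $\Lambda$ fixed, uniformly in $g$ and $\tau_1$.

On $(\Sigma\cap B_{3\Lambda})\times[\tau_0,\tau_1]$ we have $f=v$ once $\tau_0$ is large. By \eqref{eq:vsmall} and \eqref{eq:v}, the function $v$ is Lipschitz there, with a constant that depends on $\Lambda$ but not on $\tau_0$. Its initial values are $O(\epsilon)$, and so is its spacetime $L^2$ norm, by \eqref{eq:L2}. Hence
\begin{equation}\label{eq:inner}
|w|\leq o(1)\sqrt{-t}\qquad\text{where }\dist(\cdot,\Ocal)\leq2\Lambda\sqrt{-t}.
\end{equation}

Now let $z\in\bar M_t$ with $\rho:=\dist(z,\Ocal)>\Lambda\sqrt{-t}$. Put $t':=\max\{t_0,-\rho^2/\Lambda^2\}$, so that $0\leq t-t'\leq\rho^2/\Lambda^2$. In $B_{\rho/2}(z)$, both the flow and the model family move with speed at most $C/\rho$. Following the model family backward, we find $z'\in\bar M_{t'}$ with $|z-z'|\leq C\rho/\Lambda^2$.

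We have $\dist(z',M^g_{t'})\leq o(1)\rho$. This follows from \eqref{eq:initial} if $t'=t_0$, and from \eqref{eq:inner} otherwise. Following the flow forward from the nearest point gives
\[
\dist(z,M^g_t)\leq\big(o(1)+C\Lambda^{-2}\big)\rho .
\]
Since the graph has small slope, $|w(z,t)|\leq2\dist(z,M^g_t)$. Together with \eqref{eq:inner}, this gives $\sup|w|/d\leq o(1)+C\Lambda^{-2}$, with $C$ independent of $\Lambda$. As $\Lambda$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
Take $\tau_0$ so large that Lemma \ref{lem:improve} holds, that the initial hypersurfaces are $\frac\delta2$-close, and that $C_1\epsilon^2<c_1$. At any time when the flow is $\delta$-close and $Q=\epsilon^2$, inequality \eqref{eq:Q} gives
\begin{equation}\label{eq:exit}
Q'\geq c_1\epsilon^2-C_1\epsilon^4>0 .
\end{equation}
For $g\in\Bcal$, let $\tau_*(g)$ be the supremum of those $\tau_1\geq\tau_0$ for which the hypotheses of Lemma \ref{lem:improve} hold. We claim that $\tau_*(g)=\infty$ for some $g$.

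Suppose not. By the curvature bound and Lemma \ref{lem:improve}, each flow remains smooth and $\delta$-close slightly beyond $\tau_*(g)$. Hence $Q(\tau_*(g))=\epsilon^2$. By \eqref{eq:exit}, we have $Q<\epsilon^2$ before $\tau_*(g)$ and $Q>\epsilon^2$ immediately after it. Continuous dependence on initial data now shows that $\tau_*$ is continuous on $\Bcal$. Also $\tau_*=\tau_0$ on $\partial\Bcal$.

Since $Q(\tau_*(g))>0$, the map
\[
g\longmapsto f_+(\cdot,\tau_*(g))
\]
takes $\Bcal$ continuously into $E\setminus\{0\}$. On $\partial\Bcal$ it equals the linear isomorphism $g\mapsto g_+$, which is not null-homotopic as a map $\partial\Bcal\to E\setminus\{0\}$. This contradiction proves the claim.

Choose $g$ with $\tau_*(g)=\infty$, and put $M_t:=M^g_t$. The graphs of $sg$, for $0\leq s\leq1$, give the isotopy in (i). The flow is $\delta$-close for all $t\in[t_0,0)$, which gives (ii).

Finally, \eqref{eq:L2} shows that $\int_{\tau_0}^\infty\norm f^2d\tau<\infty$. Since $v$ is uniformly Lipschitz in $(X,\tau)$ on each compact subset of $\Sigma$, it tends to $0$ locally uniformly as $\tau\to\infty$. By \eqref{eq:higher}, it does so locally smoothly. As all of $M_t$ is a graph over $\bar M_t$, this proves (iii).
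\end{proof}

\end{document}
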